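\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\QQ}{{\mathcal Q}}
\newcommand{\OO}{{\mathcal O}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hess}{Hess}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remarks}[lemma]{Remarks}

\begin{document}

\title[A Torelli theorem for critical values]
{Lyashko-Looijenga maps and a Torelli theorem for the critical values
of quasihomogeneous singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Adding general terms of lower weighted degree to a quasihomogeneous
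singularity gives a polynomial with $\mu$ different critical values.
How many polynomials share these values? For the simple and the simple
elliptic singularities, there is one for each Stokes matrix modulo
signs, by work of Looijenga, Deligne, Hertling and Roucairol. We settle
all other cases, in any number of variables: the polynomial is unique
up to a coordinate change. So each of these singularities is determined
by the critical values of one general polynomial morsification. In
particular, a general polynomial of degree at least 3 in at least 2
variables is determined by its critical values up to an affine
coordinate change, except for cubics in 2 or 3 variables and quartics
in 2 variables. The main tool is a Hodge theoretic lower bound for the
Hessian at a critical point.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s1}

\noindent
An algebraic part and a Hodge theoretic part lead to the main result of
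this paper. It completes the calculation of the degrees of the
algebraic Lyashko-Looijenga maps of quasihomogeneous singularities.

Give variables $x_1,\dots,x_n$ weights $w_1,\dots,w_n\in\Q\cap(0,\frac12)$.
A {\it quasihomogeneous singularity} is a weighted homogeneous
polynomial $f$ of degree 1 with an isolated critical point at 0.
(Variables of weight $\frac12$ split off as squares, so we leave them
out.) Its Milnor number and the degree of its Hessian determinant are
\[
\mu=\prod_i\Bigl(\frac1{w_i}-1\Bigr),\qquad
\hat c=\hat c(f)=\sum_i(1-2w_i).
\]
By K.~Saito \cite{Sa74}, $f$ is simple if and only if $\hat c<1$, and
simple elliptic if and only if $\hat c=1$.

We call a polynomial $F$ {\it admissible} if it is the sum of such an
$f$, its {\it principal part}, and of terms of degree $<1$. The
admissible polynomials with weights $w$ form an irreducible variety
$\PP(w)$. Two admissible polynomials are {\it equivalent} if one is
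mapped to the other by an isomorphism of the polynomial rings, viewed
as algebras filtered by the weighted degree. If all weights are equal,
these isomorphisms are the affine coordinate changes. An admissible $F$
has $\mu$ critical values $u_1,\dots,u_\mu$, counted with multiplicities.
They define the {\it Lyashko-Looijenga map}
\begin{equation}\label{1.1}
LL:\PP(w)\to\{\text{monic polynomials of degree }\mu\},\quad
F\mapsto\prod_{j=1}^\mu(\tau-u_j).
\end{equation}

If the $u_j$ are pairwise different, a distinguished system of paths
yields a distinguished basis of vanishing cycles and thus a Stokes
matrix, both up to signs \cite{AGV88}. Looijenga \cite{Lo74} proposed
to keep the paths fixed and to let $F$ run through a fiber of $LL$. For
the simple singularities, he and Lyashko \cite{Ly79} found the degree
of $LL$, and he and Deligne \cite{De74} identified a general fiber in
the universal unfolding with the set of distinguished bases modulo
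signs. Hertling and Roucairol \cite{HR18} did both for the simple
elliptic singularities, building on a covering theorem of Jaworski
\cite{Ja86}. In these cases $LL$ is dominant, and the equivalence
classes in a general fiber correspond bijectively to the Stokes
matrices modulo signs. Their numbers \cite[Corollary 7.3]{HR18} fill
the first four lines of the following table.
\begin{equation}\label{1.2}
\begin{array}{l|l}
\text{type of }f&\text{classes in a general nonempty fiber}\\ \hline
A_\mu\ (\mu\geq2)&(\mu+1)^{\mu-2}\\
D_4,\ D_\mu\ (\mu\geq5)&9,\quad(\mu-1)^{\mu-1}\\
E_6,\ E_7,\ E_8&3456,\quad118098,\quad2531250\\
\widetilde E_6,\ \widetilde E_7,\ \widetilde E_8&
76545,\quad7168000,\quad593744256\\
\text{any other weight system}&1
\end{array}
\end{equation}

The last line is proved here. Our main result, theorem \ref{t5.1}, is
stronger. It holds for {\it every} principal part, and it compares
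polynomials with different weights and different numbers of variables:

\medskip
{\it Let $\hat c(f)>1$, and let $F$ be a general polynomial with
principal part $f$. Let $G$ be an admissible polynomial whose principal
part $g$ satisfies $\hat c(g)\geq\hat c(f)$. If $F$ and $G$ have the
same critical values, with multiplicities, then they are equivalent.}
\medskip

This is a Torelli theorem in which $\mu$ unordered numbers are the only
data. No lattice and no monodromy is given. On the contrary, the
critical values single out the Stokes matrix, although $f$ has
infinitely many of them \cite{Eb18}.

For $\hat c>1$ the map $LL$ is not dominant, but this alone does not
force degree one. In the related problem for projections of plane
curves \cite{OS15}\cite{AM22}, the 12 branch points of a quartic lie on
a hypersurface, and still a general fiber consists of 120 classes
\cite{Va01}. The main difficulty in our problem is that $LL$ is not
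proper: $g$ can degenerate while the critical values stay bounded. In
\cite{HR18} such degenerations are controlled by explicit
compactifications of three 1-parameter families. We replace this by an
inequality which holds for all weights.

The proof runs as follows. Suppose that $G$ follows $F$ while the lower
terms of $F$ vary. By the Euler-Jacobi formula, the quotients of the
Hessians of $F$ and $G$ are the values of a polynomial $q$ of small
degree at the critical points of $F$. The inequality bounds the
coefficients of $q$ by a Hodge norm of $g$. Liouville's theorem for
plurisubharmonic functions then shows that $q$ has degree 0 and that
$g$ does not move. After this, the correspondence between $F$ and $G$
is unramified in codimension one. So it is a map, and this map lifts to
a coordinate change.

Some ingredients have well known models. Duality in the Jacobi algebra
is also the basis of Donagi's generic Torelli theorem \cite{Do83}. The
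recovery of an unfolding from the normalization of its discriminant
goes back to Teissier \cite{Te77} and Wirthm\"uller \cite{Wi80}. In one
variable, a bound for the Hessian follows from P\'olya's area
inequality for lemniscates.

Section \ref{s2} is the algebraic part. Section \ref{s3} is the Hodge
theoretic part, its result is the inequality in theorem \ref{t3.2}.
Section \ref{s4} studies families with equal critical values. Section
\ref{s5} contains the main theorem and its corollaries.

\section{Polynomial unfoldings of quasihomogeneous singularities}\label{s2}

\noindent
From now on, {\it degree} means weighted degree unless stated
otherwise. Let $P_a$, $P_{<a}$ and $P_{\leq a}$ be the subspaces of
$\C[x]$ spanned by the monomials of degree $a$, $<a$ and $\leq a$. Let
$\QQ(w)\subset P_1$ be the open set of quasihomogeneous singularities,
and let $G_w$ be the group of graded automorphisms of $\C[x]$. We write
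$\Hess F$ for the Hessian determinant.

Choose a common denominator $\ell$ of all weights under consideration.
Then $\C^*$ acts on $\PP(w)$ by
\begin{equation}\label{2.1}
(r\cdot F)(x)=r^\ell F(r^{-\ell w_1}x_1,\dots,r^{-\ell w_n}x_n).
\end{equation}
The principal part $f$ is unchanged, and $r\cdot F\to f$ for $r\to0$.
A quantity which gets multiplied by $r^{\ell a}$ is said to have degree
$a$. The critical values have degree 1, the $i$-th coordinate of a
critical point has degree $w_i$, and the Hessian at a critical point
has degree $\hat c$.

\subsection{Jacobi algebras and residues}\label{s2.1}
Fix $f\in\QQ(w)$. For $F\in f+P_{<1}$, let $J_F\subset\C[x]$ be the
ideal of the partial derivatives, and put $A_F=\C[x]/J_F$. The
$\partial_if$ form a regular sequence, so $A_f$ is the graded algebra
associated to $A_F$. Choose monomials $m_1=1,m_2,\dots,m_\mu$ which give
a basis of $A_f$. They give a basis of each $A_F$, and those of degree
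$\leq a$ span the image of $P_{\leq a}$. Their degrees are symmetric
around $\hat c/2$. As $\deg\partial_if>\frac12$, we have
$J_F\cap P_{<1/2}=0$, and all $x_i$ occur among the $m_b$.

Let $\Res_F:A_F\to\C$ be the sum of the Grothendieck residues at the
critical points. By local duality \cite[ch.~5]{GH78}, the pairing
$\Res_F(\phi\psi)$ is nondegenerate, and $A_F$ is the orthogonal sum of
its local algebras. If all critical points $p_j$ are nondegenerate, then
\[
\Res_F(\phi)=\sum_{j=1}^\mu\frac{\phi(p_j)}{\Hess F(p_j)}.
\]

\begin{lemma}\label{t2.1}
(a) (Euler-Jacobi) $\Res_F$ vanishes on $P_{<\hat c}$. In $A_F$, the
orthogonal complement of the image of $P_{<1}$ is the image of
$P_{\leq\hat c-1}$.

(b) For each subscheme $\Sigma\subset\operatorname{Spec}A_F$ of length
$\leq4$, the map $P_{<1}\to\OO_\Sigma$ is surjective.
\end{lemma}

{\bf Proof:}
(a) For $\phi\in P_a$, the function $F\mapsto\Res_F(\phi)$ is
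holomorphic on $f+P_{<1}$ and has degree $a-\hat c$. So it is zero if
$a<\hat c$. Thus the two images are orthogonal. Their dimensions add up
to $\mu$ by the symmetry of the degrees.

(b) The images in $\OO_\Sigma$ of the polynomials of ordinary degree
$\leq0,\leq1,\leq2,\dots$ grow strictly until they fill $\OO_\Sigma$.
The space $P_{<1}$ contains all polynomials of ordinary degree $\leq2$.
This proves the claim unless $\Sigma$ has length 4 and lies in a line.
In that case, some $\partial_iF$ has a nonzero restriction to the line,
and this restriction has ordinary degree $\geq4$. So a monomial of
$\partial_iF$ has at least four factors $x_j$ which are not constant on
the line. One of them has $w_j<\frac14$. Then $1,x_j,x_j^2,x_j^3$ lie
in $P_{<1}$ and span $\OO_\Sigma$.\hfill$\Box$

\subsection{Normal forms}\label{s2.2}
Let $N=N_f$ be the span of the $m_b$ of degree $<1$. Write $F_t=f+t$
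for $t=\sum t_bm_b\in N$. The coordinate $t_b$ has degree
$1-\deg m_b>0$. The space $N$ maps isomorphically to the image of
$P_{<1}$ in $A_{F_t}$. Let $U$ be the group of automorphisms
$x_i\mapsto x_i+a_i$ with $a_i\in P_{<w_i}$. Let $\Aut(f)\subset G_w$
be the stabilizer of $f$.

\begin{lemma}\label{t2.2}
(a) The map $U\times N\to f+P_{<1}$, $(\Phi,t)\mapsto F_t\circ\Phi$, is
an isomorphism. The group $\Aut(f)$ acts on $N$, and its orbits are the
equivalence classes of the polynomials $F_t$.

(b) The restriction of $LL$ to $N$ is a finite morphism.
\end{lemma}

{\bf Proof:}
(a) This is a $\C^*$-equivariant map between affine spaces whose
coordinates have positive degrees. So it suffices that its differential
$(a,t)\mapsto\sum a_i\partial_if+t$ at the fixed point is bijective.
Surjectivity holds by the choice of $N$. An element of the kernel has
$t=0$, and then $a_i\in J_f\cap P_{<1/2}=0$ by regularity of the
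sequence $(\partial_if)$. The second claim follows because the group of
filtered automorphisms is $U\rtimes G_w$.

(b) By equivariance, it suffices to show that $t=0$ if $t$ is small and
all critical values of $F_t$ are zero. By the theorem of Gabrielov,
Lazzeri and L\^e \cite[ch.~3]{AGV88}, such an $F_t$ has only one
critical point. So $t$ lies in the $\mu$-constant stratum. By Varchenko
\cite{Va82}, this stratum in the universal unfolding
$f+\sum_{b=1}^\mu t_bm_b$ is given by $t_b=0$ for all $b$ with
$\deg m_b<1$.\hfill$\Box$

\subsection{Collisions of critical values}\label{s2.3}
Let $B_k\subset N$ be the closed set where $F_t$ has at most $\mu-k$
different critical values. So $B_1$ is the union of the caustic and the
Maxwell stratum.

\begin{lemma}\label{t2.3}
For $k=1,2$, the set $B_k$ has codimension $\geq k$.
\end{lemma}

{\bf Proof:}
Let $t$ be a general point of a component $B$ of $B_k$. Along $B$ near
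$t$, the critical points $p$ move holomorphically with constant Milnor
numbers, and equal critical values stay equal. Consider a polynomial
$\xi\in T_tB\subset N$. The derivative of the critical value at $p$ in
the direction $\xi$ is $\xi(p)$.

If $p$ has corank $\leq1$, then the germs at $p$ form a trivial family
along $B$, up to additive constants. So $\xi$ is constant on the
critical scheme at $p$. If $p$ has corank $\geq2$, differentiate the
equation $dF_t(p)=0$. It shows that $d\xi(p)$ vanishes on the kernel of
the Hessian matrix. So $\xi$ is constant on the first order
neighborhood of $p$ in the critical scheme, which has length $\geq3$.

Therefore, above a critical value of multiplicity $\geq l$ with
$l\in\{2,3\}$, the critical scheme has a subscheme of length $l$ on
which each $\xi\in T_tB$ is constant. For $k=1$ we obtain one of length
2. For $k=2$ we obtain one of length 3 or two disjoint ones of length
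2. By lemma \ref{t2.1} (b), this imposes $k$ independent linear
conditions on $\xi\in N$.\hfill$\Box$

\section{A lower bound for the Hessian}\label{s3}

\subsection{A Hodge norm}\label{s3.1}
Let $d$ be three times the least common denominator of the weights. Put
\[
a=\sum_iw_i+\frac1d,\qquad k=\lfloor a\rfloor,\qquad
e=(k+1-a)d-1,\qquad\beta=\frac n2-a.
\]
The choice of $d$ gives $2a\notin\Z$. Hence $e\in\{0,\dots,d-2\}$ and
$\beta\notin\Z$. Also $2d\beta\in\Z$.

Give two new variables $z$ and $s$ the weight $\frac1d$. Each
quasihomogeneous singularity $h(x,z)$ defines an $n$-dimensional
quasismooth hypersurface
\[
X_h=\{h(x,z)=s^d\}\subset{\mathbb P}(dw_1,\dots,dw_n,1,1).
\]
Let $\Omega$ be the contraction of $dx\wedge dz\wedge ds$ with the
Euler field. We use the following classical results.

\medskip
(H1) \cite{St77}\cite[ch.~4]{Do82} The groups $H^n_{prim}(X_h)$ form a
variation of Hodge structure, polarized by the cup product. The map
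$\phi\mapsto\operatorname{res}(\phi\,\Omega/(h-s^d)^{l+1})$ identifies
the part of degree $l+1-\sum w_i-\frac2d$ of the Jacobi algebra of
$h-s^d$ with the graded piece $\operatorname{Gr}^{n-l}$ of the Hodge
filtration.

(H2) \cite[\S7]{Sc73} Suppose that the smallest nonzero step of the
Hodge filtration of a polarized variation is a line bundle with
holomorphic frame $\omega$. Then the Levi form of $-\log\|\omega\|^2$
at a tangent vector $\xi$ is $\|\theta_\xi\omega\|^2/\|\omega\|^2$.
Here $\|\cdot\|$ is the Hodge norm, and $\theta_\xi\omega$ is the class
of $\nabla_\xi\omega$ in the next graded piece.

(H3) \cite[\S\S3--4]{Sc73} A polarized variation with trivial monodromy
on the punctured unit disk extends to the disk. A period map on the
disk decreases distances, for the Poincar\'e metric and a suitable
invariant metric on the period domain. Therefore each flat section
$\delta$ satisfies $\|\delta\|_\sigma\leq C\|\delta\|_0$ for
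$|\sigma|\leq R<1$, where $C$ depends only on $R$ and the Hodge numbers.
\medskip

The $d$-th roots of unity $\zeta$ act on $X_h$ by $s\mapsto\zeta s$.
Let $V\subset H^n(X_h,\C)$ be the eigenspace of the nontrivial
character $\zeta^{e+1}$. It consists of primitive classes. By (H1), its
graded piece $\operatorname{Gr}^{n-k-j}$ is the part of degree $j$ of
$A_h$, multiplied by $s^e$. So the smallest nonzero step of its Hodge
filtration is spanned by
\[
\omega(h)=\operatorname{res}\frac{s^e\,\Omega}{(h-s^d)^{k+1}}.
\]
We define
\begin{equation}\label{3.1}
\nu(f)=\|\omega(f-z^d)\|^2>0\qquad\text{for }f\in\QQ(w).
\end{equation}

\begin{lemma}\label{t3.1}
The function $-\log\nu$ is plurisubharmonic on $\QQ(w)$. Suppose that
its pull back by a holomorphic map $Z\to\QQ(w)$ from a connected
manifold is pluriharmonic. Then the image of $Z$ lies in one
$G_w$-orbit.
\end{lemma}

{\bf Proof:}
The first claim follows from (H2). For $\xi\in P_1$, differentiation of
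the residue shows that $\theta_\xi\omega$ is the class of
$-(k+1)\xi s^e$. It vanishes only if $\xi\in J_f$. The space
$J_f\cap P_1$ is the tangent space of the orbit of $f$, and its
dimension is independent of $f$. So the orbits define a foliation. The
map from $Z$ is tangent to it, hence its image lies in a leaf.
\hfill$\Box$

\subsection{The inequality}\label{s3.2}

\begin{theorem}\label{t3.2}
Put $L=\frac2d+2\mu\beta$. There is a constant $c>0$, depending only on
the weights, with the following property. Let $F\in\PP(w)$ have
principal part $f$ and $\mu$ critical points $p_j$ with pairwise
different values $u_j$. Put $\rho_j=\min_{i\neq j}|u_i-u_j|$. Then for
each $j$
\begin{equation}\label{3.2}
\nu(f)\cdot|\Hess F(p_j)|\ \geq\ c\,\rho_j^{L}
\prod_{i\neq j}|u_i-u_j|^{-2\beta}.
\end{equation}
\end{theorem}

{\bf Proof:}
Let $h_\tau(x,z)$ be the homogenization of $F-\tau$ with the variable
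$z$. It has an isolated singularity for
$\tau\in\C-\{u_1,\dots,u_\mu\}$. In the chart $z=1$, the hypersurface
$X_{h_\tau}$ is the fiber above $\tau$ of $K(x,s)=F(x)-s^d$. The
hypersurface $X_{h_{u_j}}$ is quasismooth except for an
$A_{d-1}$-singularity at $(p_j,0)$. All constants below depend only on
the weights.

\medskip
{\it Step 1: a period.}
Choose coordinates $v$ at $p_j$ with $F=u_j+\sum v_i^2$. Write
$dx=\gamma(v)\,dv$. Then $\gamma(0)^2=2^n/\Hess F(p_j)$. The vanishing
homology of $\sum v_i^2-s^d$ contains each nontrivial character of the
group of $d$-th roots of unity once. Fix, once and for all, a generator
$\delta$ of the eigenline whose character is dual to that of $V$. It
defines a multivalued flat section of $V^*$ on $0<|\tau-u_j|<\rho_j$.
The periods of this Brieskorn-Pham singularity are
\[
\int_{\delta}\frac{v^\kappa s^e\,dv\,ds}{dK}
=c_\kappa\,(\tau-u_j)^{\beta+k+|\kappa|/2},
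\]
where $c_0\neq0$, and $c_\kappa=0$ unless all $\kappa_i$ are even. In
our chart, $\omega(h_\tau)$ is, up to a constant factor, the $k$-th
derivative in $\tau$ of the class of $s^e\,dx\,ds/dK$. As
$\beta\notin\Z$, we obtain
\begin{equation}\label{3.3}
\int_\delta\omega(h_\tau)=(\tau-u_j)^\beta\,\pi_j(\tau),\qquad
|\pi_j(u_j)|^2=\frac{c'}{|\Hess F(p_j)|},
\end{equation}
with $c'>0$. The function $\pi_j$ is holomorphic near $u_j$, and by
analytic continuation on the whole disk $|\tau-u_j|<\rho_j$.

\medskip
{\it Step 2: the norm of $\delta$.}
Let $T$ be the monodromy of $V^*$ around $u_j$. The image of $T-1$
consists of vanishing cycles, so it lies in $\C\delta$. By \eqref{3.3},
$\delta\neq0$ and $T\delta=\exp(2\pi i\beta)\delta\neq\delta$. Thus $T$
is a complex reflection with $T^{2d}=1$.

Substitute $\tau=u_j+\rho_j\sigma^{2d}$. By (H3), the real variation
$V^*\oplus\overline{V^*}$ extends to the unit disk with coordinate
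$\sigma$. By continuity, $T$ respects the Hodge decomposition of $V^*$
at $\sigma=0$. As $\C\delta$ is a whole eigenspace of $T$, the vector
$\delta$ is of pure Hodge type there. So $\|\delta\|_0^2$ is the
absolute value of the intersection number $\delta\cdot\overline\delta$.
This number is calculated in the local Milnor fiber and is a constant.
Now (H3) bounds $\|\delta\|$ for $|\sigma|^{2d}\leq\frac12$. With
\eqref{3.3} this gives
\begin{equation}\label{3.4}
|\tau-u_j|^{2\beta}|\pi_j(\tau)|^2\leq C'\,\|\omega(h_\tau)\|^2
\qquad\text{for }0<|\tau-u_j|\leq\rho_j/2.
\end{equation}

\medskip
{\it Step 3: comparison with $\tau=\infty$.}
Consider the function
\[
\phi(\tau)=-\log\|\omega(h_\tau)\|^2
+2\beta\sum_{i=1}^\mu\log|\tau-u_i|.
\]
By (H2) it is subharmonic outside of the critical values. By
\eqref{3.4} and $\pi_i(u_i)\neq0$, it is bounded above near each $u_i$.
So it extends to a subharmonic function on $\C$.

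If $\lambda^d=1/\tau$, then $h_\tau(x,\lambda z)\to f-z^d$ for
$\tau\to\infty$. The substitution $z\mapsto\lambda z$ multiplies
$\Omega$ by $\lambda$. Hence
$|\tau|^{2/d}\|\omega(h_\tau)\|^2\to\nu(f)$, and
\[
\phi(\tau)=L\log|\tau|-\log\nu(f)+o(1).
\]
The mean value $M(r)$ of $\phi$ on the circle $|\tau-u_j|=r$ is convex
in $\log r$. So $M(r)-L\log r$ is convex in $\log r$ and has a finite
limit for $r\to\infty$. Therefore it is nonincreasing, and
\[
M(\rho_j/2)\geq L\log(\rho_j/2)-\log\nu(f).
\]
On the other hand, \eqref{3.4} and the subharmonicity of $\log|\pi_j|$
give
\[
M(\rho_j/2)\leq\log C'-\log|\pi_j(u_j)|^2
+2\beta\sum_{i\neq j}\log|u_j-u_i|.
\]
These two inequalities and \eqref{3.3} prove \eqref{3.2}.\hfill$\Box$

\section{Families with equal critical values}\label{s4}

\noindent
We keep $f$, $\hat c$ and $N$ from section \ref{s2}. Let $w'$ be a
second weight system, for variables $y_1,\dots,y_{n'}$, with the same
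Milnor number $\mu$. Put $\hat c'=\sum(1-2w_i')$.

\subsection{The quotient of the Hessians}\label{s4.1}
A {\it companion family} consists of a connected complex manifold $Z$,
a locally biholomorphic map $t:Z\to N-B_1$ and a holomorphic map
$Z\to\PP(w')$, $z\mapsto G_z$, with $LL(G_z)=LL(F_{t(z)})$. The
principal part of $G_z$ is called $g_z$. The critical points of
$F_{t(z)}$ and $G_z$ with the value $u_j$ are called $p_j$ and $p_j'$.
We say that the two polynomials have {\it proportional Hessians} if
$\Hess F_{t(z)}(p_j)/\Hess G_z(p_j')$ is independent of $j$.

\begin{lemma}\label{t4.1}
Consider a companion family. Suppose that $\hat c'>1$, or that
$\hat c'=1$ and $g_z$ is constant. Then there are unique holomorphic
functions $q_b$ on $Z$ such that for all $j$
\begin{equation}\label{4.1}
\frac{\Hess F_{t(z)}(p_j)}{\Hess G_z(p_j')}
=\sum_{b:\ \deg m_b\leq\hat c-1}q_b(z)\,m_b(p_j).
\end{equation}
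\end{lemma}

{\bf Proof:}
The left hand sides are the values of a unique element
$q\in A_{F_{t(z)}}$, which depends holomorphically on $z$. Any
$\xi\in N$ lifts to a tangent vector of $Z$ at $z$. Let $\xi'\in\C[y]$
be the derivative of $G_z$ in this direction. Differentiation of $u_j$
gives $\xi(p_j)=\xi'(p_j')$. By hypothesis $\deg\xi'<\hat c'$. So lemma
\ref{t2.1} (a) for $G_z$ gives
\[
\Res_{F_{t(z)}}(q\,\xi)=\sum_j\frac{\xi'(p_j')}{\Hess G_z(p_j')}=0.
\]
Now apply lemma \ref{t2.1} (a) to $F_{t(z)}$.\hfill$\Box$

\begin{proposition}\label{t4.2}
Let $\hat c'\geq\hat c>1$. Consider a companion family where $Z$ is a
finite unramified covering of a dense Zariski open set
$N^0\subset N-B_1$. Suppose that $\C^*$ acts on $Z$ and that $t(z)$ and
$G_z$ are equivariant. Then $\hat c'=\hat c$, the Hessians are
proportional, and all $g_z$ lie in one $G_{w'}$-orbit.
\end{proposition}

{\bf Proof:}
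For each $b$ in \eqref{4.1} with $q_b\not\equiv0$, put
\[
\psi_b(z)=\log|q_b(z)|-\log\nu(g_z),\qquad
\Psi_b(t)=\max_{z:\ t(z)=t}\psi_b(z).
\]
By lemma \ref{t3.1}, these functions are plurisubharmonic on $Z$
respectively $N^0$.

We claim that $\Psi_b$ is bounded above near each point
$t^0\in N-B_2$. Let $p_j$, $j\in I$, be the critical points of
$F_{t^0}$ whose values have multiplicity 1. The rest $\Sigma$ of the
critical scheme has length 0 or 2. Suppose that a linear combination
$q$ of the $m_b$ with $\deg m_b\leq\hat c-1$ vanishes at all $p_j$ with
$j\in I$. Then $q$ lies in the summand $\OO_\Sigma$ of $A_{F_{t^0}}$.
It is orthogonal to $P_{<1}$, and $P_{<1}$ maps onto $\OO_\Sigma$, by
lemma \ref{t2.1}. So $q=0$. Therefore, uniformly for $t$ near $t^0$,
the coefficients in \eqref{4.1} are bounded by a constant times the
largest absolute value of the left hand sides with $j\in I$.

For $t$ near $t^0$, the critical values and the Hessians of $F_t$ are
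bounded, and each $u_j$ with $j\in I$ stays away from the other
critical values. Theorem \ref{t3.2}, applied to $G_z$, gives
$|\Hess G_z(p_j')|^{-1}\leq\text{const}\cdot\nu(g_z)$ for $j\in I$.
Hence $|q_b(z)|\leq\text{const}\cdot\nu(g_z)$, which is the claim.

A plurisubharmonic function extends across a proper analytic subset if
it is locally bounded above, and it always extends across an analytic
subset of codimension $\geq2$ \cite{GR56}. By the claim and lemma
\ref{t2.3}, $\Psi_b$ extends to all of $N$. In particular, it is
bounded above near 0.

The function $q_b$ has degree $\hat c-\hat c'-\deg m_b\leq0$, and
$\nu(g_z)$ is $\C^*$-invariant. So
\[
\Psi_b(r\cdot t)=\Psi_b(t)+\ell\,(\hat c-\hat c'-\deg m_b)\log|r|.
\]
The limit $r\to0$ forces $\hat c'=\hat c$ and $m_b=1$. The left hand
side of \eqref{4.1} is not zero. So indeed $\hat c'=\hat c$, the right
hand side of \eqref{4.1} is $q_1(z)$, and $q_1$ has no zeros.

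Finally, $\Psi_1$ is $\C^*$-invariant, so it is bounded above on the
vector space $N$. By Liouville's theorem it is constant. Then $\psi_1$
attains its maximum on the connected manifold $Z$ and is constant, too.
Thus $\log\nu(g_z)$ is pluriharmonic, and lemma \ref{t3.1} applies.
\hfill$\Box$

\subsection{Construction of the coordinate change}\label{s4.2}

\begin{proposition}\label{t4.3}
Let $\hat c'\geq1$ and $g\in\QQ(w')$. Write $G_{t'}=g+t'$ for
$t'\in N_g$. Let $W$ be an irreducible closed subvariety of
\begin{equation}\label{4.2}
\{(t,t')\in N\times N_g\ |\ LL(F_t)=LL(G_{t'})\}
\end{equation}
which dominates $N$. Suppose that the Hessians are proportional on a
dense open subset of $W$. Then $F_t$ and $G_{t'}$ are equivalent for
all $(t,t')\in W$.
\end{proposition}

{\bf Proof:}
By lemma \ref{t2.2} (b), the variety \eqref{4.2} is finite over $N$. So
$W$ is one of its components and is $\C^*$-invariant.

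\medskip
{\it Step 1: $W$ is a graph.}
Let $(t,t')\in W$ with $t\notin B_2$. We show that each local branch of
$W$ at this point maps isomorphically to the germ $(N,t)$. For
dimension reasons, it suffices to show that it embeds.

Suppose first that $G_{t'}$ has a degenerate critical point. It is of
type $A_2$, and the other $\mu-2$ critical values have multiplicity 1.
Near $t'$, these $\mu-2$ values and the sum of the remaining two are
holomorphic functions of $LL$. So a polynomial $\xi'\in N_g$ in the
kernel of the differential of $LL$ vanishes at all critical points.
Its class lies in the socle of the local algebra at the $A_2$-point.
Its residue is zero because $\deg\xi'<1\leq\hat c'$. The residue is
injective on this socle, so $\xi'=0$. Thus $LL|_{N_g}$ is an immersion
at $t'$, and the germ of $W$ embeds into $(N,t)$.

Now suppose that all critical points of $G_{t'}$ are nondegenerate. As
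$\mu\geq3$, some critical value has multiplicity 1. The factor of
proportionality of the Hessians can be calculated at this value, so it
has a finite nonzero limit at $(t,t')$. Hence the critical points of
$F_t$ are nondegenerate, too. The numbered critical values give
holomorphic maps $u:(N,t)\to\C^\mu$ and $u':(N_g,t')\to\C^\mu$. The map
$u'$ is an immersion because $N_g\to A_{G_{t'}}$ is injective. Each
branch of $W$ lies in $\{u=u'\}$ for a suitable numbering. So it embeds
into $(N,t)$.

Therefore the normalization of $W$ restricts to a connected unramified
covering of $N-B_2$. This space is simply connected by lemma
\ref{t2.3}. So $W\to N$ is finite and birational, hence an isomorphism.
Thus $W$ is the graph of a $\C^*$-equivariant morphism
$\varphi:N\to N_g$.

\medskip
{\it Step 2: the critical spaces are isomorphic.}
Let $C\subset\C^n\times N$ and $C'\subset\C^{n'}\times N$ be the
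critical schemes of the families $F_t$ and $G_{\varphi(t)}$. Both are
complete intersections, finite and flat over $N$. The scheme $C$ is an
affine space, since its equations can be solved for the coefficients of
$x_1,\dots,x_n$ in $t$.

The scheme $C'$ is smooth above $N-B_2$. This is clear at nondegenerate
critical points. If $G_{\varphi(t)}$ has an $A_2$-point, then so has
$F_t$, by the argument with the Hessians in step 1. Up to sums of
squares and functions of $t$, the two families have there the local
forms $x^3-3\alpha(t)x$ and $y^3-3\alpha'(t)y$. The squared difference
of the two critical values is $16\alpha^3=16\alpha'^3$. By lemma
\ref{t2.1} (b), $d\alpha\neq0$. So $d\alpha'\neq0$, and
$C'=\{y^2=\alpha'(t)\}$ is smooth there.

By Serre's criterion $C'$ is normal. Both $C$ and $C'$ map finitely to
the discriminant $\{(\tau,t)\ |\ LL(F_t)(\tau)=0\}$, and both maps are
isomorphisms above $N-B_1$. So both are its normalization. We obtain an
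isomorphism $\C[C']\to\C[C]$ of graded $\C[N]$-algebras which maps the
class of $G_{\varphi(t)}$ to the class of $F_t$.

\medskip
{\it Step 3: a lift.}
Choose homogeneous representatives for the images of the $y_i$. They
define a graded $\C[N]$-algebra homomorphism
$\Phi:\C[N][y]\to\C[N][x]$. At $t=0$ it induces an isomorphism
$A_g\to A_f$. The ideals $J_g$ and $J_f$ lie in the squares of the
maximal ideals. So $\Phi$ is bijective on the cotangent spaces at 0.
As all degrees are positive, $\Phi$ is an isomorphism.

The polynomials $H=\Phi(G_{\varphi(t)})$ and $F_t$ in $\C[N][x]$ are
homogeneous of degree 1. Their derivatives in $x$ generate the same
ideal $J$, the ideal of $C$, and $H-F_t\in J$. Write
$H-F_t=\sum a_i\partial_iF_t$ with $a_i$ homogeneous of degree $w_i$.
Differentiation gives $\sum_ia_i\partial_i\partial_jF_t\in J$ for all
$j$. The ring $\C[C]$ is a domain, and $\Hess F_t$ is not zero in it.
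Hence $a_i\in J$. But $J$ is generated in degrees $>\frac12>w_i$. So
$a_i=0$ and $H=F_t$. For each $t$, $\Phi$ specializes to the desired
filtered isomorphism.\hfill$\Box$

\section{The Torelli theorem and its corollaries}\label{s5}

\begin{theorem}\label{t5.1}
Let $f$ be any quasihomogeneous singularity which is neither simple nor
simple elliptic. There is a dense Zariski open subset of $f+P_{<1}$
whose elements $F$ have the following property. Let $G$ be an
admissible polynomial, with any weights and any number of variables,
whose principal part $g$ satisfies $\hat c(g)\geq\hat c(f)$. If
$LL(G)=LL(F)$, then $G$ is equivalent to $F$. In particular, $g$ is
obtained from $f$ by a graded coordinate change.
\end{theorem}

{\bf Proof:}
Only finitely many weight systems $w'$ have Milnor number $\mu$. Indeed,
$n'<\mu$, and for each $i$ the polynomial $g$ contains a monomial
$y_i^{k_i}y_{j(i)}$, as its singularity is isolated. Here
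$2\leq k_i<1/w_i'\leq\mu+1$, and these monomials determine $w'$. So we
can fix $w'$ with $\hat c'\geq\hat c$. By lemma \ref{t2.2} (a), it
suffices to consider $F=F_t$ with $t\in N$.

Let $E$ be the set of pairs $(t,G)\in(N-B_1)\times\PP(w')$ such that
$LL(G)=LL(F_t)$ and $G$ is not equivalent to $F_t$. The filtered
isomorphisms form an algebraic variety (possibly empty), so $E$ is
constructible. It is also $\C^*$-invariant. Assume that its image in
$N$ is dense.

Then its image is also dense in the hyperplane $\{t_1=1\}$. Choose an
irreducible variety $Z_1\subset E$ which is a finite unramified
covering of a dense Zariski open subset of this hyperplane. We can take
this subset invariant under the $\ell$-th roots of unity. The action of
$\C^*$ turns $Z=\C^*\times Z_1$ into a companion family as in
proposition \ref{t4.2}, and all its pairs lie in $E$. By this
proposition, the Hessians are proportional, and all $g_z$ lie in the
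orbit of one $g$.

By lemma \ref{t2.2} (a), each $G_z$ is equivalent to some $g+t'$ with
$t'\in N_g$. A polynomial automorphism has a constant Jacobi
determinant, so the Hessians remain proportional. Thus the
constructible set of inequivalent pairs in \eqref{4.2} with
$t\notin B_1$ and with proportional Hessians dominates $N$. This
contradicts proposition \ref{t4.3}, applied to a dominating component
of its closure.\hfill$\Box$

\begin{corollary}\label{t5.2}
(a) Let $w$ be a weight system with $\hat c>1$. The fiber of $LL$ above
a general point of $LL(\PP(w))$ is one equivalence class. For a fixed
distinguished system of paths, all polynomials in this fiber have the
same Stokes matrix modulo signs.

(b) Let $n\geq2$ and $D\geq3$. Consider the polynomials of ordinary
degree $D$ in $n$ variables whose leading form has an isolated
singularity. Among them, a general one is determined by its critical
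values up to an affine coordinate change if and only if
$(n,D)\notin\{(2,3),(2,4),(3,3)\}$.
\end{corollary}

{\bf Proof:}
(a) The points of $LL(\PP(w))$ with two inequivalent preimages form a
constructible set. By theorem \ref{t5.1}, its preimage is not dense in
any of the spaces $f+P_{<1}$. So this preimage is not dense in
$\PP(w)$, and the set is not dense in $LL(\PP(w))$. A coordinate change
preserves vanishing cycles and their intersection numbers.

(b) Here $\hat c=n(D-2)/D$. This is $>1$ except in the three listed
cases. They have the types $D_4$, $\widetilde E_7$ and $\widetilde E_6$,
and table \eqref{1.2} applies to them.\hfill$\Box$

\bigskip
By lemma \ref{t2.2} (b), $Y_f=LL(N_f)$ is a closed irreducible variety.
It is the variety of critical values of the polynomials with principal
part $f$. The next result includes the simple elliptic singularities.

\begin{corollary}\label{t5.3}
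Let $f$ and $g$ be quasihomogeneous singularities which are not simple.

(a) $Y_f=Y_g$ if and only if $f$ and $g$ are equivalent.

(b) The map $LL:N_f\to Y_f$ has degree $|\Aut(f)|$, and $N_f/\Aut(f)$
is the normalization of $Y_f$.

(c) Suppose $\dim N_f=\mu-1$, which holds for the simple elliptic and
for the 14 exceptional unimodal singularities. Then $Y_f$ is a
hypersurface. Its equation, as a homogeneous symmetric polynomial in
$u_1,\dots,u_\mu$, has the degree
\begin{equation}\label{5.1}
\frac{\mu!}{|\Aut(f)|\cdot\prod_{b:\ \deg m_b<1}(1-\deg m_b)}.
\end{equation}
\end{corollary}

{\bf Proof:}
By symmetry we can suppose $\hat c(g)\geq\hat c(f)$. For general
$t\in N_f$, each $t'\in N_g$ with $LL(g+t')=LL(F_t)$ gives a polynomial
equivalent to $F_t$. For $\hat c(f)>1$ this is theorem \ref{t5.1}. For
$\hat c(f)=1$, only $m_1=1$ occurs in lemma \ref{t4.1}. So proposition
\ref{t4.3} applies to each dominating component of \eqref{4.2}. This
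proves (a), whose other direction is clear.

For $g=f$, it shows that a general fiber of $N_f\to Y_f$ is an
$\Aut(f)$-orbit. Let $\Phi$ be a filtered automorphism which preserves
$F_t$, where $t\notin B_1$. It fixes each critical point. So
$\Phi(x_i)-x_i\in J_{F_t}\cap P_{<1/2}=0$. Thus the general orbit is
free, and (b) follows.

The coefficients of $\prod(\tau-u_j)$ have the degrees $1,\dots,\mu$. Let
$R$ be the degree of the equation of $Y_f$. By (b), $\C[N_f]$ is a
graded $\C[Y_f]$-module of rank $|\Aut(f)|$. The leading terms at 1 of
the two Hilbert series give
$\prod_b(\deg t_b)^{-1}=|\Aut(f)|\cdot R/\mu!$. This is (c).
\hfill$\Box$

\begin{remarks}\label{t5.4}
(i) For $E_{12}$, that is $f=x_1^3+x_2^7$, the group $\Aut(f)$ has
order 21. By \eqref{5.1}, the relations between the 12 critical values
are generated by one relation of degree $2\cdot3^7\cdot7^9$.

\medskip
(ii) Pairwise different critical values do not suffice in theorem
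\ref{t5.1}. Take two inequivalent monic polynomials $H_1$ and $H_2$ of
degree $D\geq5$ in one variable with the same $D-1$ different critical
values, and a general monic $H$ of degree $D$. Then $H_1(x_1)+H(x_2)$
and $H_2(x_1)+H(x_2)$ have the same $(D-1)^2$ different critical
values. They are inequivalent, because each linear symmetry of
$x_1^D+x_2^D$ permutes the coordinate axes.

\medskip
(iii) Some condition on $\hat c(g)$ is necessary, as $LL$ is surjective
for the type $A_\mu$. Theorem \ref{t5.1} covers all $g$ with the weights
of $f$. The case $1<\hat c(g)<\hat c(f)$ is left open. There some of the
functions $q_b$ in the proof of proposition \ref{t4.2} have positive
degree.
\end{remarks}

\end{document}
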